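\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title[Optimal equidistribution of single orbits]
{The optimal rate of equidistribution of a single orbit of an Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of negative curvature. We show that some geodesics
of $M$ integrate every smooth function on the unit tangent bundle with an error
$O((\log T)/T)$ at time $T$, and that this order cannot be improved for any geodesic.
The initial vectors of these geodesics form a set of full Hausdorff dimension. We also find the
optimal exponent for observables of any finite regularity. The results are proved
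in the wider setting of transitive Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\phi^t)$ be a flow on a closed connected manifold $X$, preserving an ergodic
probability measure $\mu$. For a continuous function $f$ and a point $x$, write
\[
E_T(f,x):=\int_0^T f(\phi^t x)\,dt-T\int f\,d\mu .
\]
By Birkhoff's theorem, $E_T(f,x)=o(T)$ for almost every $x$. We ask how small this
error can be along one well chosen orbit, for all times and all smooth functions at once.
For a linear flow of Diophantine slope on a torus, it stays bounded. For a hyperbolic
flow, the behaviour of typical orbits is very different. Ratner \cite{Ra2} proved the central
limit theorem for Anosov flows in 1973, and it follows from the work of Denker and
Philipp \cite{DP} that, for almost every $x$, the error reaches the size
$\sqrt{T\log\log T}$, unless $f$ is cohomologous to a constant.

The search for exceptionally well distributed orbits of a chaotic system goes back
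to Korobov \cite{Ko}, who asked in 1955 for the least possible discrepancy of the sequence
$(b^nx)_{n\ge1}$ modulo one, where $b\ge 2$ is an integer. In 1999, Levin \cite{Le}
constructed a number $x$ for which the counting error on intervals is
$O((\log N)^2)$. Later, Levin and Volinsky \cite{LV} obtained a power of $\log N$ for
hyperbolic integer matrices acting on a torus. Both constructions depend on the
linearity of the map. For geodesic flows in negative curvature, we know of no earlier
example of an orbit whose errors are $o(\sqrt T)$ for all smooth functions.

We answer the question for smooth observables of Anosov flows. For geodesic flows,
the result reads as follows.

\begin{thm}\label{geo}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature.
Let $(\phi^t)$ be the geodesic flow on the unit tangent bundle $X$, and $\mu$ the
normalized Liouville measure. The set
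\[
\{x\in X:\ E_T(f,x)=O(\log T)\ \text{for every } f\in C^\infty(X)\}
\]
has full Hausdorff dimension, whereas the set
\[
\{x\in X:\ E_T(f,x)=o(\log T)\ \text{for every } f\in C^\infty(X)\}
\]
is empty.
\end{thm}

From now on, $(\phi^t)$ is any transitive $C^\infty$ Anosov flow on a closed connected manifold
$X$ of dimension $D+1$, and $\mu$ is the equilibrium state of a H\"older continuous
potential. We fix $\alpha\ge0$ such that, for some constant $C$,
\begin{equation}\label{frost}
\mu(B(x,\rho))\le C\rho^{\alpha}\qquad(x\in X,\ \rho>0).
\end{equation}
The value $\alpha=0$ is always allowed. An invariant smooth volume is an equilibrium
state of this kind \cite{BR}, and for it we can take $\alpha=D+1$. For $s>0$, let
$\|\cdot\|_{C^s}$ be the usual H\"older norm, and set
\[
\Delta_s(T,x):=\sup\{|E_T(f,x)|:\ \|f\|_{C^s}\le1\}.
\]
Theorem \ref{geo} is contained in our main theorem, in which $\dim_H$ stands for
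the Hausdorff dimension.

\begin{thm}\label{main}
\emph{(i)} Let $G$ be the set of points $x$ such that, for every $s>0$, as $T\to\infty$,
\[
\Delta_s(T,x)=
\begin{cases}
O(\log T)&\text{if } s>D,\\
O((\log T)^4)&\text{if } s=D,\\
O(T^{1-s/D}(\log T)^3)&\text{if } s<D.
\end{cases}
\]
Then $G$ meets every non-empty open set in a set of Hausdorff dimension at least $\alpha$.
In particular, $G$ is dense.

\emph{(ii)} For every $x\in X$, there is $f\in C^\infty(X)$ such that
\[
\limsup_{T\to\infty}\frac{|E_T(f,x)|}{\log T}>0 .
\]

\emph{(iii)} If \eqref{frost} holds with $\alpha=D+1$, then for every $s>0$ there is $c>0$
such that $\Delta_s(T,x)\ge cT^{1-s/D}$ for all $x\in X$ and $T\ge1$.
\end{thm}

Thus the optimal order is exactly $\log T$ as soon as $s>D$. When the flow preserves a smooth
volume, the threshold $D$ cannot be lowered, and one orbit achieves the optimal power of $T$
for all $s$ simultaneously. The proof of (iii) applies to any curve of length $O(T)$.
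Hence, for $s<D$, an orbit can be as well distributed as an arbitrary curve of the same
length, up to a power of $\log T$. We do not determine the best power of $\log T$
for $s\le D$, and our results do not settle Korobov's original question about intervals.

Taking a suspension, we get a version in discrete time.

\begin{cor}\label{diffeo}
Let $F$ be a $C^\infty$ Anosov diffeomorphism of a closed connected manifold of dimension $D$,
preserving a smooth volume $\mu$ of total mass one. For every $x$ in a set of full Hausdorff
dimension, every $s>D$ and every $f\in C^s$, we have
\[
\sum_{n<N}f(F^nx)=N\int f\,d\mu+O(\log N).
\]
There is no point for which the error is $o(\log N)$ for all $f\in C^\infty$.
\end{cor}

The upper bounds come from a statement on an arbitrary sequence of observables.

\begin{thm}\label{seq}
Let $A\ge1$, and let $(g_k)_{k\ge1}$ be real functions on $X$ such that $|g_k|\le A$ and
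$g_k$ is Lipschitz with constant $Ak^A$. The set of points $x$ such that
\[
\sup_{k\ge1}\ \sup_{T\ge2}\ \frac{|E_T(g_k,x)|}{\sqrt k\,\log^2(k+1)\,\log T}<\infty
\]
is non-empty and has Hausdorff dimension at least $\alpha$.
\end{thm}

The proof is a random Cantor construction driven by vector balancing. The balancing
theorems of Banaszczyk \cite{Ba}, of Alweiss, Liu and Sawhney \cite{ALS} and of Kulkarni, Reis and
Rothvoss \cite{KRR} require the vectors to be fixed before the signs are chosen. Along an orbit,
however, each choice changes the vectors that follow. We get around this by growing many
pieces of the orbit in parallel, one symbol at a time. Within one round the vectors are fixed.
There are $O(\log T)$ rounds, and their errors add up like independent Gaussian variables.
This gives one factor $\sqrt{\log T}$, and a union bound gives the other.

The passage from signs to sample points by repeated halving is classical in discrepancy
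theory \cite{MWW}, and it was combined with subgaussian signs by Dwivedi and Mackey \cite{DM}. In our
version, one sign is shared by a whole group of pieces. This keeps almost all of the
entropy and yields the dimension bound.

\section{Basic tools}

We collect here the results on vector balancing and on symbolic dynamics that we need.
The letter $C$ denotes constants whose value may change from line to line.

Let $|\cdot|$ be the Euclidean norm on $\R^K$. We say that a random vector $Y$ is
\emph{$\tau$-subgaussian} if
\[
\E\, e^{\langle\lambda,Y\rangle}\le e^{\tau^2|\lambda|^2}\qquad(\lambda\in\R^K).
\]
If each $Y_j$ is $\tau_j$-subgaussian conditionally on $Y_1,\dots,Y_{j-1}$, then
$\sum_jY_j$ is $(\sum_j\tau_j^2)^{1/2}$-subgaussian.

\begin{lem}[Kulkarni, Reis and Rothvoss \cite{KRR}]\label{signs}
There is an absolute constant $C$ with the following property. For any vectors $v_1,\dots,v_m$ in the
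unit ball of $\R^K$, there are random signs $\xi_1,\dots,\xi_m\in\{-1,1\}$ such that
$\sum_{i\le n}\xi_iv_i$ is $C$-subgaussian for every $n\le m$.
\end{lem}

In \cite{KRR}, the conclusion is that the one-dimensional projections of these sums have
$\psi_2$-norm at most $10$. Multiplying all the signs by one independent fair sign gives the form above.
We may therefore assume that $(\xi_i)$ and $(-\xi_i)$ have the same law.

In the next two lemmas, $\mathcal A$ is a finite alphabet, $N\ge2$ and $R\ge1$ are integers,
$J=\lceil\log_2N\rceil$, and the constants are absolute.

\begin{lem}\label{letters}
For $1\le i\le N$, let $P_i$ be a probability measure on $\mathcal A$, and let $v_i$ be a map from the
support of $P_i$ to the unit ball of $\R^K$, with $\int v_i\,dP_i=0$. There are random letters
$a_i$ in the support of $P_i$ such that, for every $n\le N$, the sum $\sum_{i\le n}v_i(a_i)$ is
$CR$-subgaussian and
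\[
\PP(a_1=b_1,\dots,a_n=b_n)\le 2^{2n/R+J}\prod_{i\le n}P_i(b_i)
\qquad(b_1,\dots,b_n\in\mathcal A).
\]
\end{lem}

\begin{proof}
For each $i$, independently, draw a list of $2^J$ independent letters with law $P_i$.
For a sublist $\ell$, let $\bar v_i(\ell)$ be the average of $v_i$ over $\ell$.

Any list $\ell$ of length $2^j$ can be divided into two halves $\ell^+$ and $\ell^-$ such that
\begin{equation}\label{half}
\bar v_i(\ell^\pm)=\bar v_i(\ell)\pm d,\qquad |d|\le2^{(1-j)/2}.
\end{equation}
Indeed, if we pair the entries and separate each pair at random, then
$\E|d|^2\le2^{-2j}\cdot2^{j-1}\cdot4$. Divide the $i$-th list repeatedly in this way, down to single
entries, by a rule which depends on that list only. At each division, toss an independent fair coin
to decide which half is called $\ell^+$. A string of $J$ signs now designates an entry of the
$i$-th list, and a fixed string designates a uniformly distributed entry. Consequently, if a string is
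fixed in advance for each $i$, the designated letters are independent, with laws $P_i$.

We choose the strings in $J$ steps, indexed by $j=J,J-1,\dots,1$. Before step $j$, each
index $i$ has a current list $\ell_i$ of length $2^j$, with a vector $d_i$ given by \eqref{half}.
Cut $\{1,\dots,N\}$ into groups of $Rj^2$ consecutive indices, the last group being possibly shorter.
Any sum of vectors $d_i$ within a group has norm at most
\[
\rho_j:=Rj^22^{(1-j)/2}.
\]
Apply Lemma \ref{signs} to the sums over the groups, divided by $\rho_j$, and replace
each $\ell_i$ by the half which carries the sign of its group. After the last step, $\ell_i$ consists
of one letter $a_i$.

Fix $n$, and follow the quantity $\sum_{i\le n}\bar v_i(\ell_i)$. Its initial value is a sum of
$n2^J$ independent centred vectors of norm at most $2^{-J}$. Since $n\le2^J$, it is $1$-subgaussian by
Hoeffding's lemma. Its change at step $j$ is a partial sum as in Lemma \ref{signs}, multiplied by
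$\rho_j$, plus a symmetric term of norm at most $\rho_j$ which comes from the group containing $n$.
By the Cauchy--Schwarz inequality, this change is $C\rho_j$-subgaussian, conditionally on all that
precedes. As $\sum_j\rho_j^2\le CR^2$, the first assertion follows.

The strings of the indices $i\le n$ are determined by
\[
\sum_{j\le J}\Big\lceil\frac n{Rj^2}\Big\rceil\le\frac{2n}R+J
\]
signs. For each fixed value of these signs, the designated letters are $b_1,\dots,b_n$ with probability
$\prod_{i\le n}P_i(b_i)$. A union bound gives the second assertion.
\end{proof}

\begin{lem}\label{words}
For $1\le i\le N$, let $Q_i$ be a probability measure on $\mathcal A^L$, and let $F_i$ be a map from its
support to $\R^K$, with $\int F_i\,dQ_i=0$. Suppose that the conditional expectation of $F_i$ under
$Q_i$ changes by a vector of norm at most $1$ at each step when the letters are revealed from left to right.
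There are random words $w_i$ in the support of $Q_i$ such that, with probability at least $3/4$,
\[
\max_{n\le N}\Big\|\sum_{i\le n}F_i(w_i)\Big\|_\infty\le CR\sqrt{L\log(NK)},
\]
and such that, for all $n\le N$ and all words $z_1,\dots,z_n$,
\[
\PP(w_1=z_1,\dots,w_n=z_n)\le2^{L(2n/R+J)}\prod_{i\le n}Q_i(z_i).
\]
\end{lem}

\begin{proof}
We proceed in $L$ rounds. Suppose that the first $l-1$ letters of all the words are known. Let $P_i$ be the
conditional law, under $Q_i$, of the $l$-th letter given the first $l-1$ letters of $w_i$. Let $v_i(a)$ be
the change of the conditional expectation of $F_i$ when this letter is $a$. Choose the $l$-th letters by
Lemma \ref{letters}.

Multiplying the bounds on the conditional probabilities over the $L$ rounds gives the second assertion.
Moreover, $\sum_{i\le n}F_i(w_i)$ is a sum of $L$ conditionally $CR$-subgaussian vectors, so it is
$CR\sqrt L$-subgaussian. Each of its coordinates exceeds $u$ in absolute value with probability at most
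$2\exp(-u^2/(4C^2R^2L))$. It remains to sum over $n$ and over the $K$ coordinates.
\end{proof}

We turn to the coding of the flow. By the work of Bowen \cite{Bo1}, Ratner \cite{Ra1} and
Bowen and Ruelle \cite{BR}, there are a transitive two-sided subshift of finite type $(\Sigma,\sigma)$,
given by a transition matrix on an alphabet $\mathcal A$, H\"older continuous maps $\pi:\Sigma\to X$ and
$r:\Sigma\to(0,\infty)$, and an invariant Gibbs measure $\nu$ of a H\"older potential on $\Sigma$, such that
$\phi^{r(\omega)}\pi(\omega)=\pi(\sigma\omega)$ and
\begin{equation}\label{coding}
\int f\,d\mu=\frac1{\int r\,d\nu}\int_\Sigma\int_0^{r(\omega)}f(\phi^t\pi(\omega))\,dt\,d\nu(\omega)
\end{equation}
for all bounded Borel functions $f$. The measure $\mu$ has full support. Replacing $\sigma$ by a
power restricted to one cyclic component, we may assume that the subshift is mixing.

For an admissible word $w$, let $[w]$ be the cylinder of sequences which read $w$ from position $0$.
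Non-empty cylinders have positive measure, and the Gibbs property gives
\begin{equation}\label{quasi}
C^{-1}\nu[w]\,\nu[w']\le\nu[ww']\le C\nu[w]\,\nu[w']
\end{equation}
whenever $ww'$ is admissible. In particular, $\nu[w]\ge e^{-C|w|}$, where $|w|$ is the length of $w$.

Furthermore, there is $\theta\in(0,1)$ with the following property. Let $I$ be a non-empty finite interval of
$\Z$. Let $P$ be either $\nu$, or $\nu$ conditioned on the values of all the coordinates in $I$. If the
events $V$ and $W$ depend only on the coordinates to the left and to the right of $I$, respectively, then
\begin{equation}\label{mix}
|P(V\cap W)-P(V)P(W)|\le C\theta^{|I|}P(V)P(W).
\end{equation}
For $P=\nu$, this is the exponential $\psi$-mixing of Gibbs measures \cite[Chapter 1]{Bo2}. In the conditioned
case, recall that the conditional probability of a word on $[-l,-1]$, given the coordinates $\omega_0,\omega_1,\dots$,
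is the exponential of a Birkhoff sum of a normalized one-sided H\"older potential, when the concatenation
is admissible \cite[Chapters 2 and 3]{PP}. It therefore varies by a factor $\exp(O(\theta^n))$, uniformly in $l$, once
$\omega_0,\dots,\omega_{n-1}$ are fixed, and \eqref{mix} follows. We take $\theta$ so close to $1$ that $\pi$ and $r$
vary by $O(\theta^m)$ on the cylinders defined on $[-m,m]$.

For a finite set $S\subset\Z$, let $\E_S$ denote the conditional expectation under $\nu$ given the coordinates
in $S$. It is defined at every point of $\Sigma$.

\begin{lem}\label{local}
Let $H\ge1$, and let $\psi:\Sigma\to[-1,1]$ vary by at most $H\theta^m$ on each cylinder defined on $[-m,m]$,
for every $m\ge0$. Let $t\in\Z$ and $n\ge0$. Let $S$ be a union of at most two finite intervals, and let $S'$ be a finite subset of
$[t+n,\infty)$ or of $(-\infty,t-n]$. Then
\[
|\E_{S\cup S'}(\psi\circ\sigma^t)-\E_S(\psi\circ\sigma^t)|\le\min\{2,\ CH\theta^{n/10}\}.
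\]
\end{lem}

\begin{proof}
We may assume that $n$ is large and, by symmetry, that $S'$ lies to the right of $t$. Put $m=\lfloor n/2\rfloor-1$. At the
cost of an error $O(H\theta^m)$, we replace $\psi\circ\sigma^t$ by a function $\Phi$ of the coordinates in
$[t-m,t+m]$, with $|\Phi|\le1$.

There are at least $n/2$ integers strictly between $t+m$ and $t+n$, and $S$ cuts them into at most five intervals.
One of these, say $I$, has length at least $n/10$, and it is either contained in $S$ or disjoint from $S$.
Fix $\omega\in\Sigma$. Let $P$ be $\nu$ conditioned on the coordinates of $\omega$ in $S\cap I$, and let $V$ be
the cylinder of $\omega$ on the part of $S$ to the left of $I$. Both $\E_S\Phi(\omega)$ and
$\E_{S\cup S'}\Phi(\omega)$ are averages of $\Phi$, with respect to $P$, over a set $V\cap W$, where $W$ depends on the
coordinates to the right of $I$. By \eqref{mix}, both differ by $O(\theta^{|I|})$ from the average of $\Phi$ over $V$.
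\end{proof}

\section{Balanced orbits}

This section is devoted to Theorem \ref{seq}. Constants may depend on the flow, on $\mu$ and on $A$.
Their dependence on the integer parameter $R$ is always displayed. Set
\[
\psi_k(\omega):=\int_0^{r(\omega)}\Big(g_k(\phi^t\pi(\omega))-\int g_k\,d\mu\Big)\,dt,
\qquad \gamma_k:=\sqrt k\,\log^2(k+1).
\]
By \eqref{coding}, we have $\int\psi_k\,d\nu=0$. Moreover, $|\psi_k|\le C$, and $\psi_k$ varies by
$O(k^A\theta^m)$ on the cylinders defined on $[-m,m]$. We first construct finite pieces of orbit.

\begin{lem}\label{finite}
Let $R\ge1$. For every sufficiently large $N$, there is a random admissible word $W$ of length $N$ with
the following two properties.

\emph{(a)} For all $\omega\in[W]$, $n\le N$ and $k\ge1$,
\[
\Big|\sum_{0\le t<n}\psi_k(\sigma^t\omega)\Big|\le CR\,\gamma_k\log N .
\]

\emph{(b)} For every admissible word $w$ of length $n\le N$,
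\[
\PP(W\text{ begins with }w)\le\exp\big(3n/R+C\log^2N\big)\,\nu[w].
\]
\end{lem}

\begin{proof}
Property (a) is trivial for $k>N^2$. We thus put $K=N^2$ and consider the vector-valued function
$\psi:=(\psi_k/\gamma_k)_{k\le K}$. Let $L$ be the least positive even integer with
$N^{2A}\theta^{L/20}\le N^{-2}$. It is of order $\log N$.

\smallskip
{\bf Decomposition of the sums}: For $i\in\Z$, set
\[
I_i:=[2iL,\,2iL+L),\qquad I_i':=[2iL+L,\,2iL+2L),
\]
\[
\Psi_i:=\sum_{2iL+L/2\,\le\, t\,<\,2iL+5L/2}\psi\circ\sigma^t .
\]
For each $t$ in this sum, the interval $[t-L/2,t+L/2]$ is contained in $I_i\cup I_i'\cup I_{i+1}$. Hence,
uniformly on $\Sigma$ and in the norm $\|\cdot\|_\infty$,
\[
\Psi_i=\E_{I_i\cup I_i'\cup I_{i+1}}\Psi_i+O(LN^{-2}).
\]
Each such $t$ is also at distance at least $L/2$ from one of $I_i$ and $I_{i+1}$. Suppose, for instance, that
this holds for $I_{i+1}$. By Lemma \ref{local}, both $\E_{I_{i+1}}(\psi\circ\sigma^t)$ and
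$(\E_{I_i\cup I_{i+1}}-\E_{I_i})(\psi\circ\sigma^t)$ are then $O(N^{-2})$. Summing over $t$, we get
\[
\E_{I_i\cup I_{i+1}}\Psi_i=\E_{I_i}\Psi_i+\E_{I_{i+1}}\Psi_i+O(LN^{-2}).
\]
Define
\[
Y_i:=\E_{I_i}(\Psi_{i-1}+\Psi_i),\qquad
Z_i:=\E_{I_i\cup I_i'\cup I_{i+1}}\Psi_i-\E_{I_i\cup I_{i+1}}\Psi_i .
\]
Let $L\le n\le N$, and let $p$ be the largest integer with $2pL+L\le n$. Since $\|\psi\|_\infty\le C$, the
estimates above give
\begin{equation}\label{decomp}
\sum_{0\le t<n}\psi\circ\sigma^t=\sum_{0\le i<p}Y_i+\sum_{0\le i<p}Z_i+O(L).
\end{equation}
The two sums on the right depend only on the coordinates in $[0,n)$. For $n<L$, the left-hand side is $O(L)$.

\smallskip
{\bf Choice of the word}: Let $S$ be a union of at most two finite intervals and let $a\in\Z$. By Lemma \ref{local},
\[
\sum_{t\in\Z}\big|(\E_{S\cup\{a\}}-\E_S)(\psi_k\circ\sigma^t)\big|
\le C\sum_{n\ge0}\min\{1,k^A\theta^{n/10}\}\le C\log(k+1).
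\]
The series $\sum_k\gamma_k^{-2}\log^2(k+1)$ converges. Therefore, in the Euclidean norm,
\begin{equation}\label{incr}
|(\E_{S\cup\{a\}}-\E_S)\Psi_i|\le C .
\end{equation}

The vector $Y_i$ is a function of the word which occupies $I_i$, and it has mean zero when this word is
distributed according to $\nu$. By \eqref{incr}, we can apply Lemma \ref{words} to a constant multiple of the
$Y_i$. This provides random words $u_0,\dots,u_{N-1}$, which we place on $I_0,\dots,I_{N-1}$.

Now condition on these words. By \eqref{mix}, since $L$ is large, the set of sequences which read $u_i$ on $I_i$ and
$u_{i+1}$ on $I_{i+1}$ has measure at least $\frac12\nu[u_i]\nu[u_{i+1}]$. Let $Q_i$ be the law of the word
on $I_i'$, under $\nu$ conditioned on this set. The vector $Z_i$ has become a function of that word, with mean zero
under $Q_i$. By \eqref{incr}, Lemma \ref{words} applies again. It provides random words
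$u_0',\dots,u_{N-2}'$, which we place on $I_0',\dots,I_{N-2}'$.

Each word $u_iu_i'u_{i+1}$ is admissible, hence so is $u_0u_0'u_1u_1'\cdots u_{N-1}$. Let $W$ be its prefix of
length $N$. With probability at least $1/2$, all the partial sums of the $Y_i$ and of the $Z_i$ have norm
$\|\cdot\|_\infty$ at most
\[
CR\sqrt{L\log(NK)}\le CR\log N .
\]
On this event, (a) follows from \eqref{decomp}. We condition on it, which multiplies probabilities by at most $2$.

\smallskip
{\bf Probability of a prefix}: Let $n\le N$ and $q=\lceil n/(2L)\rceil$. By \eqref{quasi}, we have
$Q_i(z)\le C\nu[z]$ for every word $z$ of length $L$. Thus, by Lemma \ref{words} and \eqref{quasi} again,
the probability that $u_0u_0'\cdots u_{q-1}'u_q$ equals a given admissible word $z$ is at most
\[
2^{2L(2(q+1)/R+J)}\,C^{q+1}\,\nu[z]
\le\exp\big(2n/R+Cn/L+C\log^2N\big)\,\nu[z].
\]
For large $N$, we have $C/L\le1/R$. Summing over the words $z$ which begin with $w$, we obtain (b).
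\end{proof}

\begin{proof}[Proof of Theorem \ref{seq}]
Fix $R$, put $N_j=2^{2^j}$, and let $j_0$ be large. Take independent words $W_j$ of lengths $N_j$, for
$j\ge j_0$, as in Lemma \ref{finite}. Since the subshift is mixing, we can join them one after the other by
connecting words of a fixed length. This defines $\omega_0\omega_1\omega_2\cdots$. We draw the negative coordinates
according to $\nu$ conditioned on $\omega_0$. Let $m$ be the law of the sequence $\omega\in\Sigma$ so obtained.

Let $n\ge2$, and let $W_j$ be the last of these words which meets $[0,n)$. If $j>j_0$, then $N_{j-1}\le n$.
In all cases, it follows that
\[
\sum_{j_0\le i\le j}\log N_i\le C_R\log n,\qquad \sum_{j_0\le i\le j}\log^2N_i\le C_R\log^2n .
\]
By (a), for $m$-almost every $\omega$,
\[
\Big|\sum_{0\le t<n}\psi_k(\sigma^t\omega)\Big|\le C_R\,\gamma_k\log n\qquad(k\ge1,\ n\ge2).
\]
Put $r_0=\min r$, and let $x=\phi^\tau\pi(\omega)$ with $0\le\tau\le r_0$. For $T\ge2$, the quantity
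$E_T(g_k,x)$ differs by $O(1)$ from such a sum with $n=O(T)$, uniformly in $k$. Hence the set in the theorem
carries the non-zero measure
\[
\tilde m(B):=\int_\Sigma\int_0^{r_0}\mathbf 1_B(\phi^\tau\pi(\omega))\,d\tau\,dm(\omega).
\]
In particular, it is not empty.

By (b) and \eqref{quasi}, every cylinder $V$ defined on $[-n,n]$ satisfies
\[
m(V)\le\exp\big(3n/R+C_R\log^2n\big)\,\nu(V)\le C_R\,e^{4n/R}\,\nu(V).
\]
There is a constant $b$, independent of $R$, with the following property. For small $\rho>0$ and
$n=\lceil b\log(1/\rho)\rceil$, each map $\phi^\tau\circ\pi$ with $0\le\tau\le r_0$ sends these cylinders to sets of
diameter at most $\rho$. Summing over the cylinders whose image meets a ball $B(y,\rho)$, integrating in $\tau$, and
using \eqref{coding} and \eqref{frost}, we find
\[
\tilde m(B(y,\rho))\le C_R\,e^{4n/R}\,\mu(B(y,2\rho))\le C_R\,\rho^{\alpha-4b/R}.
\]
By the mass distribution principle \cite[Section 4.1]{Fa}, the set in the theorem has Hausdorff dimension at
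least $\alpha-4b/R$. We conclude by letting $R$ tend to infinity.
\end{proof}

\section{Smooth observables}

We now deduce the upper bounds of Theorem \ref{main}. The variation of a function along the flow
contributes only a bounded error, which is why the threshold is $D$ rather than $D+1$.

\begin{proof}[Proof of Theorem \ref{main} (i)]
Cover $X$ by finitely many flow boxes, indexed by $a$. Each of them has smooth coordinates
$(y,t)\in(0,1)^D\times(-\tau,\tau)$ in which the flow is generated by $\partial_t$. Let $(\chi_a)$ be a smooth
partition of unity, with $\chi_a$ compactly supported in the $a$-th box. Choose $\beta\in C_c^\infty((-\tau,\tau))$
with $\int\beta=1$, and $\zeta_a\in C_c^\infty((0,1)^D)$ equal to $1$ on the projection of the support of $\chi_a$.
For $h\in\Z^D$, define a smooth function on $X$, supported in the $a$-th box, by
\[
g_{a,h}(y,t):=\beta(t)\,\zeta_a(y)\,e^{2\pi i\langle h,y\rangle}.
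\]
List the real and imaginary parts of these functions by increasing $|h|$. The rank of a function of
frequency $h$ is of order $(1+|h|)^D$, so Theorem \ref{seq} applies. Every point $x$ that it provides satisfies
\begin{equation}\label{weyl}
|E_T(g_{a,h},x)|\le C_x(1+|h|)^{D/2}\log^2(2+|h|)\,\log T\qquad(T\ge2).
\end{equation}
Let us check that $x\in G$.

Let $\|f\|_{C^s}\le1$; constants may now depend on $s$. Set
\[
f_a(y):=\int(\chi_af)(y,t)\,dt .
\]
The function $\chi_af-\beta\zeta_af_a$ has integral zero in $t$ for each $y$. It is therefore the derivative
along the flow of a continuous function which is compactly supported in the box and bounded by $C$. Its
integrals over orbit segments are $O(1)$, and its mean with respect to the invariant measure $\mu$ is zero. Hence
\[
E_T(f,x)=\sum_aE_T(\beta\zeta_af_a,x)+O(1).
\]

We regard $f_a$ as a function on $\R^D/\Z^D$, with $\|f_a\|_{C^s}\le C$. By Jackson's theorem and Parseval's
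identity, the sum of $|\hat f_a(h)|^2$ over $1+|h|\ge2^j$ is $O(2^{-2js})$. By the Cauchy--Schwarz inequality,
\[
\sum_{2^j\le1+|h|<2^{j+1}}|\hat f_a(h)|\le C\,2^{j(D/2-s)}.
\]
Put $H=\lceil T^{1/D}\rceil$. The de la Vall\'ee Poussin mean of order $H$ of $f_a$ is a trigonometric
polynomial of degree $O(H)$. Its coefficients are bounded in modulus by those of $f_a$, and it differs from $f_a$ by
$O(H^{-s})$ uniformly. With \eqref{weyl}, this gives
\[
|E_T(f,x)|\le C_x\log T\sum_{j\ge0,\ 2^j\le CH}(j+1)^2\,2^{j(D-s)}+O(TH^{-s})+O(1).
\]
The three bounds which define $G$ follow. Thus $G$ is non-empty and $\dim_HG\ge\alpha$.

Finally, $G$ is invariant under the flow, and its points have dense orbits because $\mu$ has full support.
For a non-empty open set $O$, the set $G$ is therefore the union of the sets $\phi^t(G\cap O)$ with $t$ rational.
Consequently, $G\cap O$ is non-empty and has the same Hausdorff dimension as $G$.
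\end{proof}

\section{Lower bounds}

The logarithm is forced by the closed orbits. A well distributed orbit has to come very close to them,
and it then follows them for a long time.

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Suppose that $E_T(f,x)=o(\log T)$ for every $f\in C^\infty(X)$. By the Banach--Steinhaus theorem in the
Fr\'echet space $C^\infty(X)$, there are $k\ge1$ and $C$ such that
\begin{equation}\label{unif}
|E_T(f,x)|\le C\|f\|_{C^k}\log T\qquad(f\in C^\infty(X),\ T\ge2).
\end{equation}
Let $\omega\in\Sigma$ be periodic, so that $p=\pi(\omega)$ lies on a closed orbit $\Gamma$. In \eqref{coding},
restrict the integration to the cylinder of $\omega$ on $[-n,n]$, where $n$ is a large multiple of
$\log(1/\rho)$, and to times at most a small multiple of $\rho$. This shows that, for some $b>0$ and all small $\rho$,
\[
\mu(B(p,\rho))\ge\rho^{\,b}.
\]

Let $T$ be large and put $\rho=T^{-1/(2b+2k)}$. Take a smooth function $f\ge0$ which equals $1$ on $B(p,\rho)$, is
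supported in $B(p,2\rho)$, and satisfies $\|f\|_{C^k}\le C\rho^{-k}$. If the orbit of $x$ avoided $B(p,2\rho)$ up to
time $T$, then \eqref{unif} would give $T\rho^{\,b}\le C\rho^{-k}\log T$, which is false. Hence
$\phi^tx\in B(p,2\rho)$ for some $t\in[0,T]$.

Fix, independently of $T$, a smooth function $f_0$ which vanishes on a neighbourhood of $\Gamma$ and has
$\int f_0\,d\mu=1$. Orbits separate at most exponentially fast. So there is $c>0$, independent of $T$, such that
$\phi^{t+u}x$ stays in that neighbourhood for $0\le u\le c\log T$. It follows that
\[
E_{t+c\log T}(f_0,x)-E_t(f_0,x)=-c\log T .
\]
But our assumption implies that $\sup_{0\le u\le2T}|E_u(f_0,x)|=o(\log T)$. This is a contradiction.
\end{proof}

The last part of the theorem follows from the usual lower bound argument for quadrature
formulas, which is due to Bakhvalov \cite{Bk}.

\begin{proof}[Proof of Theorem \ref{main} (iii)]
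For small $\rho$, the $\rho$-neighbourhood of $\{\phi^tx:0\le t\le T\}$ is covered by $O(T/\rho)$ balls of radius
$2\rho$. Its measure is thus $O(T\rho^D)$, which is at most $1/2$ when $\rho$ is a sufficiently small multiple of
$T^{-1/D}$. By mollifying an indicator function, we get a smooth function $f\ge0$ which vanishes on the orbit segment, equals
$1$ outside this neighbourhood, and satisfies $\|f\|_{C^s}\le C\rho^{-s}$. Then $|E_T(f,x)|\ge T/2$, whence
$\Delta_s(T,x)\ge T\rho^s/(2C)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diffeo}]
The suspension of $F$ with constant roof $1$ is a transitive Anosov flow on a manifold of dimension $D+1$, and it
preserves the smooth volume $\mu\times dt$. The set $G$ of Theorem \ref{main} is invariant under this flow, so it has
the form $G_0\times[0,1)$. Hence $\dim_HG_0=D$.

Let $\beta\in C_c^\infty((0,1))$ have integral $1$. The Birkhoff sums of $f$ are the ergodic integrals of
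$f(y)\beta(t)$ at integer times, which gives the upper bound on $G_0$. Conversely, the ergodic integrals of a smooth function
$\tilde f$ on the suspension are, up to a bounded error, the Birkhoff sums of the smooth function
$y\mapsto\int_0^1\tilde f(y,t)\,dt$. The last assertion therefore follows from Theorem \ref{main} (ii).
\end{proof}

\end{document}
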